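\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\tor}{\mathrm{tor}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
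\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\title[A Schottky theorem for affine varieties]{A Schottky theorem for affine varieties of log general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $U$ be a smooth affine variety of dimension $n$ and of log general type. We prove that, outside a set of Hausdorff dimension at most $2n-2$, the holomorphic discs centred at a point of $U$ form a compact family. In particular the Kobayashi--Royden indicatrix is bounded almost everywhere. This gives Lang's conjecture on Kobayashi hyperbolicity for affine varieties, with an exceptional set that has at most the dimension of a divisor but is not shown to be algebraic. It applies to the complement of every smooth hypersurface of degree at least $n+2$ in $\PP^n$.
\end{abstract}
\maketitle

\section{Introduction}

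\subsection{Background}
The Kobayashi--Royden indicatrix $\mathcal I_x$ of a complex manifold $U$ at $x$ is, up to closure, the set of derivatives $f'(0)$ of holomorphic discs $f\colon\D\to U$ with $f(0)=x$. Recent work shows that bounds on discs force the canonical class to be positive. OpenAI \cite{OAI} proved that a compact hyperbolic K\"ahler manifold has ample canonical bundle. Qin and Tian \cite{QT} removed the K\"ahler assumption and showed that all subvarieties are of general type. Zhang \cite[Theorem~C]{Zha} showed that a nef canonical bundle is big as soon as one indicatrix is bounded.

We study the opposite implication. Lang's strengthening of the Green--Griffiths conjecture \cite{GG,Lan}, in its logarithmic form, predicts the following.

\begin{question}\label{q:lang}
Let $U$ be of log general type. Is $\mathcal I_x$ bounded for all $x$ outside a proper algebraic subset?
\end{question}

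For $\C\setminus\{0,1\}$ this is the theorem of Landau and Schottky. For the complement of $n+2$ general hyperplanes in $\PP^n$ it comes from the work of Bloch and Cartan; see \cite{KK}. Guo, Hou and Xie \cite{GHX} proved that, for large $n$, the complement of almost every hypersurface of degree at least $2n+1$ is hyperbolic.

For an arbitrary variety of general type there are two classical tools. The Schwarz lemma for volume forms \cite{KO} controls equidimensional maps, but not single discs. Jet differentials always exist \cite{Dem11,Cad}, but their base locus may dominate the variety \cite{DR}. As far as we know, it was not known in general that even one indicatrix is bounded.

\subsection{The Schottky theorem}
A smooth affine variety $U$ is of \emph{log general type} if $K_X+B$ is big, where $X$ is a smooth compactification whose boundary $B=X\setminus U$ has simple normal crossings.

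\begin{mainthm}\label{thm:A}
Let $U$ be a smooth affine variety of dimension $n$ and of log general type. There is a set $E\subset U$ of Hausdorff dimension at most $2n-2$ with the following property. For every $x\in U\setminus E$ and $r<1$ there is a compact subset of $U$ which contains $f(\{|z|\le r\})$ for all holomorphic discs $f\colon\D\to U$ with $f(0)=x$.

In particular, $\mathcal I_x$ is bounded for every $x\notin E$, and every nonconstant entire curve in $U$ lies in $E$.
\end{mainthm}

The last sentence follows from the first part by Cauchy's estimate and Liouville's theorem.

\begin{maincor}\label{cor:B}
Let $B\subset\PP^n$ be any simple normal crossing hypersurface of degree at least $n+2$. Then the Kobayashi--Royden pseudometric of $\PP^n\setminus B$ is nondegenerate outside a set of Hausdorff dimension at most $2n-2$.
\end{maincor}

Both bounds are sharp. The complement of $n+1$ general hyperplanes is $(\C^*)^n$. For $n\ge2$, the complement of $n+2$ general hyperplanes contains hypersurfaces covered by entire curves.

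\subsection{Differential equations for discs}
Fix a closed embedding $F\colon U\to\C^N$ and put $\|F\|=(1+|F|^2)^{1/2}$. Fix a countable algebraically closed field $\kk\subset\C$ over which all the data are defined. Let $\cR$ be the coordinate ring of the infinite jet scheme of $U$ over $\kk$, with its derivation $D$. A system of algebraic differential equations for discs is an ideal of $\cR$ stable under $D$.

For a prime differential ideal $\fp$, let $W_j$ be the variety of $j$-jets that it defines and $\pi\colon W_j\to U$ the projection. We measure forms on $U$ by a Hermitian metric on $\Omega^1_X(\log B)$, and we write $|y|_{\log}$ for the size of a jet $y$ in logarithmic coordinates.

\begin{mainthm}\label{thm:C}
Let $\fp\subset\cR$ be a prime differential ideal with $\fp\cap\kk[U]=0$. For some $j$, a dense open set $Z=W_j\setminus\{\sigma=0\}$ is smooth and carries:
\begin{enumerate}
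\item[(a)] a regular foliation $\cG$ whose conormal forms vanish on $D$, so that solutions of $\fp$ lift to leaves of $\cG$;
\item[(b)] a subbundle $S\subset\pi^*\Omega^1_U$ which annihilates $\cG$;
\item[(c)] a nowhere vanishing section $\Psi$ of some $(\det S)^{\otimes e}$, $e\ge1$, such that
\begin{equation}\label{eq:cert}
 \|\Psi(y)\|\le C\,|y|_{\log}^C\,/\,\|F(y)\|\qquad(y\in Z).
\end{equation}
\end{enumerate}
\end{mainthm}

If $S=0$, then $\Psi$ plays the role of a negatively twisted jet differential that does not vanish on $W_j$. In general, Theorem~\ref{thm:C} says that the only obstruction to a new equation is a foliation with positive conormal directions.

\medskip
\emph{Strategy of Theorem~\ref{thm:A}.} Suppose that a disc solves $\fp$ and moves in a family whose centres fill an open set. Evaluating $\Psi$ on the variation fields gives a holomorphic function, and \eqref{eq:cert} makes it small where $\|F\|$ is large. This bounds the growth of the disc. Our discs do not come in families, and they solve the equations only approximately. We proceed in three steps.
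\begin{enumerate}
\item[(i)] Section~\ref{sec:alg} proves Theorem~\ref{thm:C} and uses it to stratify the jet space.
\item[(ii)] Section~\ref{sec:var} builds a substitute for the variation fields. For discs of size $\Theta$, the leaves are approximated by algebraic varieties of degree polynomial in $\Theta$. Semialgebraic geometry then supplies variations of controlled norm at all centres outside a small set.
\item[(iii)] Section~\ref{sec:proof} follows a random walk in the disc through the strata and applies the maximum principle in each of them.
\end{enumerate}

\emph{Comparison with earlier work.} Like \cite{OAI,Zha}, we play variations of discs against the canonical class, but our discs are not extremal. The idea of finding cheap variations for a non-smooth set of curves from a degree bound appears in \cite{GHX}, where the equation of a hypersurface is varied. Here the variety is fixed and the centre is varied; the selection argument follows Yomdin \cite{YC}.

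Proposition~\ref{prop:symbol} is a form of Demailly's existence theorem \cite{Dem11}. We prove it by counting, because we need it for arbitrarily singular systems. A description of entire curves by leaves of foliations was put forward in \cite{Dem21}, which we do not use. The foliation $\cG$ is the accessibility foliation of control theory \cite{AMP}. Proposition~\ref{prop:nef} adapts the algebraicity arguments of Bost \cite{Bos}, Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}. The use of Taylor series in \S\ref{sec:cert} goes back to Seidenberg \cite{Sei}.

We do not prove that $E$ is algebraic, nor that the bounds are locally uniform in $x$, so Question~\ref{q:lang} remains open. Affineness is used to control a disc by the single subharmonic function $\log\|F\|$. In a projective target, bubbles attached through long necks escape this control.

\begin{question}
Is the indicatrix of a projective manifold of general type bounded almost everywhere?
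\end{question}

\section{Preliminaries on differential fields}

\subsection*{Conventions}
We choose $X$ so that $F$ extends to a morphism $X\to\PP^N$, and let $A_0$ be the pull-back of $\cO(1)$. A complex point of a $\kk$-variety is \emph{generic} if it lies on no proper $\kk$-subvariety.

Cover $X$ by finitely many compact subsets of affine charts. On each chart fix generators $g$ of the ring of functions and equations $h$ of the components of $B$. For a $j$-jet $y$ we put $|y|_{\log}=1+\max(|D^tg|,|D^t\log h|)$, with $1\le t\le j$. By the \L ojasiewicz inequality, $|y|_{\log}\le C(1+|y|)^C$, where $|y|$ is the Euclidean norm of $(F,DF,\dots,D^jF)$.

A disc $f$ and an element $h\in\cR$ give a holomorphic function $h[f]$, with $(Dh)[f]=h[f]'$. By the Ritt--Raudenbush theorem \cite{Kol}, the radical differential ideals of $\cR$ satisfy the ascending chain condition, and each is a finite intersection of prime differential ideals.

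\subsection{The module of differentials}
Fix $\fp$ as in Theorem~\ref{thm:C}. Let $K$ be the fraction field of $\cR/\fp$, and put $K_j=\kk(W_j)$, $M=\Omega_{K/\kk}$ and $M_j=K\,dK_j$. The derivation $D$ acts on $M$ by the Lie derivative. It induces $K$-linear surjections $M_j/M_{j-1}\to M_{j+1}/M_j$. These are bijective for all $j$ at least some $j_0\ge1$; let $r$ be the common dimension.

Let $i\ge j_0$, and choose $v_1,\dots,v_r\in K_i$ whose differentials give a basis of $M_i/M_{i-1}$. Then the $D^tv_a$, $t\ge1$, are algebraically independent over $K_i$. Moreover $D$ maps $K_i$ into $K_i+\sum_aK_i\,Dv_a$.

Let $M_\tor$ be the torsion submodule of the $K[D]$-module $M$. It lies in $M_{j_0-1}$. The quotient $M/M_\tor$ is finitely generated and torsion-free over the Euclidean ring $K[D]$, hence free. Put
\[
 M^\circ=\{\theta\in M_\tor:\ \theta(D)=0\}.
\]

\begin{lemma}\label{lem:frob}
$dM^\circ\subset M^\circ\wedge M$.
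\end{lemma}
\begin{proof}
Let $\theta\in M^\circ$. The classes of $D^td\theta=dD^t\theta$ in $\Lambda^2(M/M_\tor)$ lie in the span of the differentials of a basis of $M_\tor$. Since $M/M_\tor$ is free, $\Lambda^2(M/M_\tor)$ is torsion-free. Hence $d\theta\in M_\tor\wedge M$.

If $M_\tor\ne M^\circ$, choose $\theta_0\in M_\tor$ with $\theta_0(D)=1$. Write $d\theta\equiv\theta_0\wedge\beta$ modulo $M^\circ\wedge M$, with $\beta(D)=0$. Contraction with $D$ gives $\beta\equiv D\theta\equiv0$ modulo $M^\circ$.
\end{proof}

\subsection{Models and slopes}
A \emph{model} is a smooth projective $\kk$-variety $Z$ with $\kk(X)\subset\kk(Z)\subset K$, such that $Z\to X$ is a morphism and the reduced preimage $B_Z$ of $B$ has simple normal crossings. We write $\Omega_Z=\Omega^1_Z(\log B_Z)$. Bundles are identified with their pull-backs to higher models. The \emph{polar divisor} $\Pi_Z\ge0$ is defined on a higher model by
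\[
 \cO(\Pi_Z)=\cO+\cO\cdot\Omega_Z(D).
\]
It increases with $Z$. Let $\cC\subset\varinjlim\Pic(Z)_{\mathbb Q}$ be the cone generated by the effective divisors and the classes $-\Pi_Z$.

\begin{lemma}\label{lem:unit}
For every class $L$, we have $c(K_X+B)-L\in\cC$ for large $c$.
\end{lemma}
\begin{proof}
Let $Z$ be a model of $K_j$ and $A$ very ample on $Z$, with sections $\varsigma_a$. The sections $\varsigma_a\varsigma_b$ and $\varsigma_aD\varsigma_b-\varsigma_bD\varsigma_a$ of $2A+\Pi_Z$ define a birational map on a model of $K_{j+1}$. By induction, $K_X+B$ plus a multiple of a polar divisor is big on a model of any given $K_j$.
\end{proof}

Call a $\mathbb Q$-linear functional $\alpha\colon\varinjlim\Pic(Z)_{\mathbb Q}\to\mathbb R$ \emph{admissible} if $\alpha\ge0$ on $\cC$ and $\alpha(K_X+B)=1$. Then $\alpha(\Pi_Z)=0$, and $\alpha$ is a nonzero movable curve class on each model.

Fix an admissible $\alpha$. If $E$ is a vector bundle on a model, every $K$-subspace of $E\otimes K$ is a subbundle on a higher model. So it has a degree $\alpha(\det)$ and a slope. Let $\mu_{\max}(E)$ be the supremum of the slopes of subspaces, and $\mu_{\min}(E)$ the infimum of the slopes of quotients. Both are finite.

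A $K$-linear map of bundles is \emph{bounded} if, on some model, it has poles only along an effective divisor $\Pi$ with $\alpha(\Pi)=0$. We use four facts.
\begin{enumerate}
\item[(S1)] If $\varphi\colon E\to E'$ is bounded, then $\deg(E/\ker\varphi)\le\deg\varphi(E)$.
\item[(S2)] $\mu_{\max}(E\otimes E')=\mu_{\max}(E)+\mu_{\max}(E')$.
\item[(S3)] There is a largest subspace $E^c$ maximizing $\deg-c\rk$. It has $\mu_{\min}(E^c)\ge c$, and all nonzero subspaces of $E/E^c$ have slope less than $c$. Hence bounded maps send $E^c$ into $E'^c$.
\item[(S4)] Given $Z$ and $t\ge1$, there are a model $Z'$ and a divisor $\Pi\ge0$ with $\alpha(\Pi)=0$ such that $D^t\Omega_Z\subset\Omega_{Z'}(\Pi)$ and $D^{t-1}(\Omega_Z(D))\subset\cO_{Z'}(\Pi)$.
\end{enumerate}
Fact (S1) is clear, and (S4) follows from the Leibniz rule. Fact (S2) holds for subsheaves on each model by \cite[Theorem~4.2]{GKP}, and one takes the supremum over models.

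For (S3), the function $\deg-c\rk$ is supermodular and bounded above. So the sum of two subspaces within $\varepsilon$ of the supremum is within $2\varepsilon$ of it. The largest rank of such a subspace is constant for small $\varepsilon$. A subspace of that rank then contains all the others, and is a maximizer.

\section{The differential equations}\label{sec:alg}
In \S\S\ref{sec:symbol}--\ref{sec:degS} we fix an admissible $\alpha$.

\subsection{The degree of the symbol}\label{sec:symbol}

\begin{proposition}\label{prop:symbol}
Let $j\ge j_0$ and let $Z$ be a model with $K_j\subset\kk(Z)$. Then the bundle $E=(\Omega_Z\cap M_j)/(\Omega_Z\cap M_{j-1})$ has degree at most $0$.
\end{proposition}

\begin{proof}
Suppose $\deg E>0$. Passing to a higher model, we may assume that $\kk(Z)=K_i$ with $i=j+\ell$. We may also assume that $E$ is a quotient of a bundle $E_0$ on $Z$ with a regular map $E_0\to\Omega_Z$ whose image lies in $M_j$. Let $A$ be very ample on $Z$, and let $B_1,\dots,B_s$ be the components of $B_Z$.

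\emph{Integral differential polynomials.} Let $\tau_0$ be a nonzero section of $A$, and $\tau_b$ the canonical section of $\cO(B_b)$. Treat $\tau_0,\dots,\tau_s$ as differential indeterminates over $K$. Then rational sections of the line bundles generated by $A$ and the $B_b$ can be differentiated. The \emph{variables of level} $t\ge1$ are the $D^tv_a$ and the $\varphi_{b,t}=D^t\log\tau_b$. There are $\nu=r+s+1$ of them, and we give them weight $t$.

Inside the polynomial ring over $K_i$ in all the variables, let $\cA_m$ be the $\cO_Z$-module locally generated by the products, with $\sum t\le m$, of the following elements:
\begin{itemize}
\item $D^t\varsigma/\varsigma_0$, where $\varsigma$ is a local section and $\varsigma_0$ a local generator of $A$ or of some $\cO(B_b)$;
\item $\varphi_{b,t}$, for $b\ge1$.
\end{itemize}
The sheaf $\cA_m$ is coherent and torsion-free. It has two further properties.
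\begin{enumerate}
\item[(i)] \emph{If $\cA_m\otimes L$ has a nonzero section, then $\alpha(L)\ge0$.} Take the homogeneous part of top degree in the $\varphi_{b,t}$. Locally its coefficients are polynomials in derivatives of regular functions and of logarithms of equations of $B_Z$. By (S4) they are sections of $L+\Pi$ on a higher model, with $\alpha(\Pi)=0$.
\item[(ii)] \emph{For a fixed divisor $\Gamma$, the elements of $\cA_m$ have weight at most $m$ and coefficients in $\cO(m\Gamma)$.} Each differentiation raises the weight by at most one, and the order of the poles by a bounded amount.
\end{enumerate}

\emph{Generators.} Choose $C$ large, so that $E_0(CA)$ is globally generated. The invariant logarithmic $1$-forms on the torus bundle attached to $A,B_1,\dots,B_s$ form a vector bundle on $Z$ containing $\Omega_Z$. It is generated by the $d\log\tau_b$ with $b\ge1$ and by differentials of global sections of $A$ and $A+B_b$, provided $A$ is sufficiently ample. By Serre vanishing, every section $\theta$ of $\Omega_Z(CA)$ can thus be written as $\sum H_\mu\,dG_\mu$. Here each $G_\mu$ is such a section or some $\log\tau_b$ with $b\ge1$, and $H_\mu$ is a global section of the complementary line bundle. For $k>2\ell$ put
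\[
 \Phi_k(\theta)=\sum_\mu\sum_{t\le\ell}\binom kt\,D^tH_\mu\cdot D^{k-t}G_\mu\ \in H^0(Z,\cA_k\otimes CA).
\]
By the Leibniz rule, $d\Phi_k(\theta)-D^k\theta$ involves only differentials of elements of $K_i$, of the $\tau_b$, and of variables of level less than $k-\ell$. Suppose that $\theta$ comes from $E_0(CA)$. Then $\Phi_k(\theta)$ is a linear form in the $D^{k-\ell}v_a$ plus a polynomial in variables of lower level. This linear form is the image of $\theta$ in $E(CA)$, under the isomorphism $M_j/M_{j-1}\cong M_{j+k}/M_{j+k-1}$.

Order the variables by level. Within level $t$, take first the group $(D^tv_a)_a$, and then each $\varphi_{b,t}$ as a group of its own. For $t>\ell$, each group has the following structure. There is a globally generated bundle $\mathcal E$, whose generic fibre is the space of linear forms in the group. Each element of a generating space of sections of $\mathcal E$ is, up to a polynomial in earlier variables, a section of $\cA_w\otimes C'A$. The data are
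\[
 (\mathcal E,w,C')=(E(CA),\,t+\ell,\,C),\qquad(A,\,t,\,1),\qquad(\cO,\,t,\,0).
\]
The generators are respectively the $\Phi_{t+\ell}(\theta)$, the $D^t\varsigma$ with $\varsigma\in H^0(A)$, and $\varphi_{b,t}$ with $b\ge1$.

\emph{Adding one group.} Let $h(m,L)$ be the dimension of the space of sections of $\cA_m\otimes L$ involving only the earlier variables. Define $h^+(m,L)$ in the same way with the new group included. Put $\rho=\rk\mathcal E$, $m_l=m-lw$ and $L_l=L-lC'A$. We claim that
\begin{equation}\label{eq:step}
\begin{aligned}
 h^+(m,L)\ge\sum_{l\ge0}\Bigl[&\binom{l+\rho-1}{\rho-1}h(m_l,L_l)\\
 &+\binom{l+\rho-1}{\rho}\bigl(h(m_l,L_l)-h(m_l,L_l-\det\mathcal E)\bigr)\Bigr].
\end{aligned}
\end{equation}
Filter by the degree $l$ in the new variables. Let $V$ be the space counted by $h(m_l,L_l)$, and let $e_0,\dots,e_\rho$ be general sections of $\mathcal E$. The graded piece of degree $l$ contains $V$ times every monomial of degree $l$ in the $e_a$.

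Cramer's rule gives $\delta_0e_0=\sum_{a\ge1}\delta_ae_a$, with $\delta_a\in H^0(\det\mathcal E)$. By Bertini's theorem, the divisor of $\delta_0$ is reduced, and the other $\delta_a$ do not all vanish along any of its components. It also contains no associated point of $\cA_{m_l}^{**}/\cA_{m_l}$. So the elements of $V$ divisible by $\delta_0$ at the generic points of this divisor form a subspace of dimension $h(m_l,L_l-\det\mathcal E)$. Let $V'$ be a complement.

Consider a relation $\sum_{a\le a_0}Q_a(e_1,\dots,e_\rho)\,e_0^a=0$, where $Q_0$ has coefficients in $V$ and the other $Q_a$ have coefficients in $V'$. If $a_0\ge1$, multiply by $\delta_0^{a_0}$ and reduce modulo $\delta_0$. We get $Q_{a_0}\cdot(\sum_{a\ge1}\delta_ae_a)^{a_0}\equiv0$, and so $Q_{a_0}=0$. Finally $Q_0=0$, because $e_1,\dots,e_\rho$ are generically independent. Counting monomials gives \eqref{eq:step}.

\emph{A generating function.} Put $R=\det E(CA)$, so that $\alpha(R)>rC\alpha(A)>0$. Choose positive integers $\lambda,\mu$ with
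\[
 \mu\,\alpha(A)\le(\lambda-1)\,\alpha(R)
\]
and with $\mu-rC\lambda$ as large as we wish. For $0<x<1$ put
\[
 G=\sum_{m\ge0}\ \sum_{a\in\mathbb Z}\ \sum_{b\ge0}x^{m+\lambda a-\mu b}\,h(m,aA-bR),\qquad
 \eta(k)=\prod_{t>k}(1-x^t)^{-1}.
\]
By (i), a nonzero term has $b\alpha(R)\le a\alpha(A)$, and then $\lambda a-\mu b\ge a\ge0$. By (ii), $h(m,aA-bR)$ is at most $O((1+a+m)^{\dim Z})$ times the number of monomials of weight at most $m$. The generating function of these numbers is $\eta(0)^\nu/(1-x)$, and its logarithmic derivative is $O((1-x)^{-2})$. Hence, whatever variables are allowed,
\begin{equation}\label{eq:upper}
 G=O\bigl(\eta(0)^\nu(1-x)^{-C_0}\bigr)\qquad(x\to1),
\end{equation}
where $C_0$ depends only on $\dim Z$.

With no variables, $G\ge1$. Sum \eqref{eq:step} over $m,a,b$. We find that adding a group multiplies $G$ by at least
\[
 \frac{1-x^{w+C'\lambda+\mu'}}{(1-x^{w+C'\lambda})^{\rho+1}},
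\]
where $\mu'=\mu,\lambda,0$ in the three cases. The product over all groups of level $t>\ell$ is
\[
 \frac{\eta(2\ell+C\lambda)^{r+1}}{\eta(2\ell+C\lambda+\mu)}\cdot
 \frac{\eta(\ell+\lambda)^2}{\eta(\ell+2\lambda)}\cdot\eta(\ell)^s .
\]
Since $\eta(k)\asymp(1-x)^k\eta(0)$, this is comparable to
\[
 \eta(0)^\nu(1-x)^{(2r+s+1)\ell+rC\lambda-\mu}.
\]
For large $\mu-rC\lambda$, this contradicts \eqref{eq:upper}.
\end{proof}

\subsection{Absence of negative quotients}

\begin{lemma}\label{lem:weak}
Let $L_0\subset L$ be finitely generated subfields of $K$, with $L=L_0\cdot\kk(X)$ and $L_0$ algebraically closed in $L$. Then the supremum of $\deg(\Omega_Z/(\Omega_Z\cap K\,dL_0))$ over the models $Z$ of $L$ is nonnegative.
\end{lemma}
\begin{proof}
By \cite[Theorem~2.1]{AK}, the extension is realized by a toroidal morphism $q\colon Y\to Y_0$ of smooth projective varieties. The boundaries $\Delta\supset B_Y$ and $\Delta_0$ have simple normal crossings. Let $\Delta^v$ be the part of $\Delta$ that does not dominate $Y_0$. Then
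\[
 Q=\Omega^1_Y\bigl(\log(B_Y\cup\Delta^v)\bigr)\big/q^*\Omega^1_{Y_0}(\log\Delta_0)
\]
is locally free.

The general fibre of $q$ is birational to a member of a covering family of subvarieties of $X$. So it is of log general type for the boundary $B_Y$. Hence $K_Y+B_Y+q^*H$ is big for a general, sufficiently ample divisor $H$.

Campana and P\u aun \cite[Theorem~1.3]{CP} proved that if a log smooth pair has pseudo-effective log canonical class, then every torsion-free quotient of its logarithmic cotangent bundle has pseudo-effective determinant. Logarithmic poles along a vertical divisor do not change the image in $\Omega_{L/L_0}$ at the generic point of that divisor. So the theorem, applied to $(Y,B_Y+q^*H)$, gives $\deg Q\ge0$.

Locally $Q$ is generated by $\Omega_Y$ and forms $d\log h$, where $h$ defines a component of $\Delta^v$. Let $t\in L_0$ be a local equation of $\Delta_0$. Fix an integer $m$, and take finitely many charts. Choose a model $Z$ on which all the functions $h^at^{-b}$, $0\le a,b\le m$, are morphisms to $\PP^1$.

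A divisorial valuation $v$ centred in a chart satisfies $0\le v(h)\le v(t)$. By Dirichlet's principle, some $g=h^at^{-b}$ with $a\ge1$ has $|v(g)|\le v(t)/m$. Now $d\log g\equiv a\,d\log h$ modulo $K\,dL_0$, and $d\log g$ has a pole of order at most $|v(g)|$ in $\Omega_Z$. Therefore the degree in question is at least $\deg Q-(\rk Q/m)\,\alpha(q^*\Delta_0)$. Let $m\to\infty$.
\end{proof}

\begin{proposition}\label{prop:nef}
For every $c>0$ there is a model $Z$ with $\Omega_X\subset\Omega_Z^{-c}$.
\end{proposition}

\begin{proof}
The spaces $P_Z=\Omega_Z^{-c}$ increase with $Z$. Let $P\subset M$ be their union, and let $N_Z$ be the image of $\Omega_Z$ in $M/P$. For a high enough $Z'$, $N_Z$ maps injectively and regularly to $\Omega_{Z'}/P_{Z'}$. So $\mu_{\max}(N_Z)\le-c$. Suppose that $p=\rk N_X$ is positive.

If $P_Z$ is a subbundle on $Z'$, then $d$ induces a bounded linear map $P_Z\to\Lambda^2(\Omega_{Z'}/P_{Z'})$. It vanishes by (S1) and (S2), since $-2c<-c$. So $dP\subset P\wedge M$, and the space $\fg$ of derivations of $K$ that kill $P$ is a Lie algebra.

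Let $\fg$ act on the second factor of $K\otimes_\kk K$. Say that $g\in K\otimes K$ has \emph{order at least} $t$ if the multiplication map $K\otimes K\to K$ kills $\eta_1\cdots\eta_sg$ for all $s<t$ and $\eta_a\in\fg$. Then the image of $\eta_1\cdots\eta_tg$ is a symmetric $K$-multilinear form $\lambda_t(g)$ on $\fg$. If $g\in K\otimes\kk(X)$, symmetry shows that $\lambda_t(g)\in\operatorname{Sym}^tN_X$.

We claim that for each $Z$ and $t$ there is a model $Z'$ with the following property. For every valuation $v$ of $K/\kk$ and every $g\in\cO_v\otimes\cO_{Z,v}$ of order at least $t$, the form $\lambda_t(g)$ is $v$-integral in $N_{Z'}^{\otimes t}$. Here $\cO_{Z,v}$ is the local ring at the centre of $v$. Take a model $Z_1$ on which $N_Z$ is locally free, and a frame $n_a$ at the centre of $v$. Differentiating the second factor of $g$ gives $\sum g_an_a$, where $g_a\in\cO_v\otimes\cO_{Z_1,v}$ has order at least $t-1$. Since $\lambda_t(g)=\sum\lambda_{t-1}(g_a)\otimes n_a$, the claim follows by induction.

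Let $A$ be very ample on $X$. Filter the trivial bundle $K\otimes H^0(X,mA)$ by order, and let $I_m$ be the subspace of infinite order. The $t$-th graded piece has rank $r_t\le\binom{t+p-1}{p-1}$. By the claim, its slope is at most $m\alpha(A)-ct$. A quotient of a trivial bundle has nonnegative degree, so
\[
 \sum_tr_t\,(m\alpha(A)-ct)\ge0 .
\]
At least half of $\sum r_t$ therefore comes from $t\le2m\alpha(A)/c$. Hence $I_m$ has codimension $O(m^p)$.

The Leibniz rule shows that $I_m$ is also stable under the action of $\fg$ on the first factor. So it is defined over the field $K^\fg$ of constants of $\fg$. It lies in the kernel of the multiplication map. Thus $K^\fg\cdot\kk(X)$ has transcendence degree at most $p$ over $K^\fg$.

Choose a finitely generated $L_0\subset K^\fg$ such that $L=L_0\cdot\kk(X)$ has transcendence degree at most $p$ over $L_0$, and replace $L_0$ by its algebraic closure in $L$. Since $dL_0\subset P$ and $\rk N_X=p$, we have $\Omega_Z/(\Omega_Z\cap K\,dL_0)=N_Z$ for every model $Z$ of $L$. These bundles have degree at most $-cp$, which contradicts Lemma~\ref{lem:weak}.
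\end{proof}

\subsection{The positive conormal directions}\label{sec:degS}
Put $S=\Omega_X\cap M^\circ$. It does not depend on $\alpha$.

\begin{proposition}\label{prop:degS}
$\deg S\ge\alpha(K_X+B)=1$.
\end{proposition}
\begin{proof}
Let $S_1=\Omega_X\cap M_\tor$. Contraction with $D$ is a bounded injection $S_1/S\to\cO$, so $\deg(S_1/S)\le0$. It remains to show that $\deg(\Omega_X/S_1)\le0$.

Otherwise $r\ge1$, and $\Omega_X/S_1$ contains a nonzero subspace $E$ with $\mu_{\min}(E)\ge\mu>0$. Let $\widetilde E\subset\Omega_X$ be its preimage. Put $c=\mu/2r$. By Proposition~\ref{prop:nef}, there are $Z$ and $j\ge j_0$ with $\Omega_X\subset\Omega_Z^{-c}\subset M_j$. For large $t$ and a high enough model $Z'$, consider
\[
 Q=(\Omega_{Z'}\cap M_{t+j})/(\Omega_{Z'}\cap M_{j_0-1}).
\]
It has rank $rt+O(1)$, and $\deg Q\le0$ by Proposition~\ref{prop:symbol}.

Filter $Q$ by adjoining, one at a time and in increasing order of $s$:
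\begin{itemize}
\item the images of $D^s\widetilde E$, for $s\le t$;
\item then those of $D^s\Omega_Z^{-c}$, for $s\le t$;
\item then those of $D^s\Omega_X$, for $s\le t+j$.
\end{itemize}
By the Leibniz rule and (S4), each graded piece is the image of a bounded linear map from $E$, $\Omega_Z^{-c}$ or $\Omega_X$ respectively. The first pieces have total rank at least $t-O(1)$, because $\widetilde E$ is not torsion. The last have total rank $O(1)$, because the previous ones already contain the image of $M_t$. By (S1),
\[
 \deg Q\ge\mu t-crt-O(1),
\]
which is positive for large $t$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}\label{sec:cert}
By Lemma~\ref{lem:frob}, $M^\circ$ is the conormal space of a foliation $\cG$ on $W_j$ for large $j$. After removing a hypersurface we have (a) and (b).

We claim that $\det S-\varepsilon(K_X+B)\in\cC$ for some $\varepsilon>0$. By Lemma~\ref{lem:unit}, this is clear if $-(K_X+B)\in\cC$. Otherwise
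\[
 q(L)=\inf\{c:\ c(K_X+B)-L\in\cC\}
\]
is a finite sublinear function. If the claim fails, then $q(-\det S)\ge0$. The Hahn--Banach theorem gives an admissible $\alpha$ with $\alpha(\det S)\le0$, contrary to Proposition~\ref{prop:degS}.

Since $K_X+B$ is big, we obtain models $Z'\to Y$, integers $e_0,\lambda$, and a nonzero section
\[
 \Psi_0\in H^0\bigl(Z',\,e_0\det S-A_0+\lambda\Pi_Y\bigr).
\]
It remains to remove the model $Y$ from this bound. Choose a nonzero $c\in\cR/\fp$ such that all these data are regular on $\{c\ne0\}$.

Let $V$ be one of the affine charts of $X$, small enough to trivialize $\Omega_X$ and $A_0$. Let $h$ be an equation of $B$ on $V$. Let $\cR_V\subset K$ be the ring generated by $\cO(V)$, its derivatives, and the derivatives of the logarithms of the boundary equations. It is the union of finitely generated rings $\cR_{V,j}$ of order $j$. Fix $a\ge1$ with $c_V=h^ac\in h\cR_V$. The coefficients $g$ of $\Psi_0$, in frames of $(\Lambda^{\rk S}\Omega_X)^{\otimes e_0}\otimes A_0^{-1}$, lie in $\cR_V[1/c_V]$.

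\emph{Claim: for every $k\ge1$, $c_Vg^k$ is integral over $\cR_V$.} If not, for each large $j$ there is a discrete valuation $v_j$, nonnegative on $\cR_{V,j}$, with $v_j(c_V)+kv_j(g)<0$. Then $v_j(c_V)>0$, and we normalize so that $v_j(c_V)=1$. A pointwise limit of the $v_j$ is a valuation $v\colon\cR_V\to[0,\infty]$, trivial on $\kk$, with $v(c_V)=1$ and $v(g)\le-1/k$.

Over the completed residue field of $v$, the Taylor series $\sum_tD^t(\cdot)z^t/t!$ define an analytic map $\gamma$ from the open unit disc to $V$. It avoids $B$, because the logarithmic derivatives of the boundary equations have coefficients of norm at most $1$. It lifts to $Z'$ and $Y$.

Locally on $Z'$, $g$ is a polynomial of degree at most $\lambda$ in derivatives of regular functions on $Y$ and logarithmic derivatives of equations of $B_Y$. Hence the meromorphic function $g\circ\gamma$ has no poles. For the Gauss norm of radius $\rho<1$, the operator $d/dz$ has norm $1/\rho$. So $g\circ\gamma$ has Gauss norm at most $\rho^{-\lambda}$. Letting $\rho\to1$ gives $v(g)\ge0$, a contradiction. This proves the claim.

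On the chosen compact part of $V$, integrality bounds $c_Vg^k$ by a power of $|y|_{\log}$, for jets of sufficiently high order. Since $F$ is proper, $|h|^{-1}\le C\|F\|^C$. Thus
\[
 |c|\,\|\Psi_0\|^k\le C_k\,|y|_{\log}^{C_k}\,\|F\|^{C-k},
\]
where $C$ is independent of $k$. For $k\ge C+1$, the section $\Psi=c\,\Psi_0^{\otimes k}$ satisfies \eqref{eq:cert}. Finally we enlarge $j$ and $\sigma$ so that $\Psi$ has no zeros. \qed

\subsection{Stratification of the jet space}
We are free to multiply $\sigma$ by any element of $\cR\setminus\fp$ and to increase $j$. In particular, we assume that a frame of $M^\circ$, and the matrix of $D$ in this frame, are defined over $(\cR/\fp)[1/\sigma]$. The next lemma compares the bundles $S$ of two systems.

\begin{lemma}\label{lem:compat}
Let $(\fp',\sigma',S')$ be the data attached to another prime. After enlarging $\sigma$, the following holds. Let $\cO$ be a valuation ring containing $\kk$, with a $\kk$-derivation $D$ that preserves its maximal ideal. Let $y\colon\cR/\fp'\to\cO$ be a differential homomorphism with $y(\sigma')\ne0$. Suppose that its reduction $\bar y$ kills $\fp$ but not $\sigma$. Then the reduction of $S'(y)$ is contained in $S(\bar y)$.
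\end{lemma}
\begin{proof}
Suppose that there is a counterexample for every choice of $\sigma$. An ultraproduct then gives one in which $\bar y$ has kernel exactly $\fp$. So $K$ embeds in the residue field $\kappa$ of $\cO$.

Let $\theta\in S'(y)$ be integral, and view it in $\Omega_{\cO/\kk}$. Its derivatives are linearly dependent over the fraction field. By local uniformization $\Omega_{\cO/\kk}$ is torsion-free, so they satisfy a relation over $\cO$ in which some coefficient is a unit. Hence the reduction $\bar\theta$ is a torsion element of $\Omega_{\kappa/\kk}$.

The map $M\otimes_K\kappa\to\Omega_{\kappa/\kk}$ is injective, and $(M/M_\tor)\otimes\kappa$ is free over $\kappa[D]$. So $\bar\theta\in M_\tor\otimes\kappa$. Since $\bar\theta(D)=0$, we get $\bar\theta\in S(\bar y)$, a contradiction.
\end{proof}

We now define $\sigma_0,\sigma_1,\dots\in\cR$ recursively. Let $\fa_i$ be the radical differential ideal generated by $\sigma_0,\dots,\sigma_{i-1}$, with $\fa_0=0$. If $\fa_i\cap\kk[U]=0$, choose a minimal prime $\fp_i$ of $\fa_i$ with $\fp_i\cap\kk[U]=0$. Theorem~\ref{thm:C} gives $(\sigma_i,Z_i,\cG_i,S_i,\Psi_i)$. We enlarge $\sigma_i$ so that:
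\begin{enumerate}
\item[(Z1)] $\sigma_i\fp_i\subset\fa_i$; for this it suffices that $\sigma_i$ lie in the other minimal primes of $\fa_i$.
\item[(Z2)] Lemma~\ref{lem:compat} holds for $\fp=\fp_i$ and every $\fp'=\fp_l$ with $l<i$.
\item[(Z3)] $S_i$ is trivial, and some jet coordinates $(u,w)=(u_1,\dots,u_g,w_1,\dots,w_q)$ are \'etale on $Z_i$, with $du$ a coframe of $\cG_i$.
\end{enumerate}
By the ascending chain condition, $\fa_d\cap\kk[U]\ne0$ for some $d$, and there we stop.

We embed $Z_i$ as a closed subvariety of an affine space by its jet coordinates and $1/\sigma_i$. The foliation is spanned by commuting polynomial vector fields $\xi_a=\partial_{u_a}+\sum_l\phi_{al}\partial_{w_l}$. Its conormal bundle has the frame $\vartheta_l=dw_l-\sum_a\phi_{al}\,du_a$.

\section{Variations without families}\label{sec:var}
Let $\Theta$ be a large integer and put $H=\exp((\log\Theta)^2)$. Constants $C$ do not depend on $\Theta$. For each stratum we will fix an integer $L_i$ between two positive powers of $\Theta$. Let $\mathcal Z$ be the disjoint union of the sets $\{y\in Z_i(\C):|y|\le e^{L_i}\}$.

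\subsection{Tame tangent vectors}
Let $\cL$ be a list of at most $\Theta^C$ rational functions $R(a,y)$ on the products $Z_i\times Z_{i'}$, of degree at most $\Theta^C$. Each is given as a fraction, and is evaluated only where its denominator is nonzero. We assume that $\cL$ contains the coordinates of $a$ and of $y$, divided by $e^{L_i}$ and $e^{L_{i'}}$ respectively.

Call a pair of tangent vectors $(\delta a,\delta y)$ at $(a,y)$ \emph{tame} if
\begin{equation}\label{eq:tame}
 |dR(\delta a,\delta y)|\le H\qquad\text{for all }R\in\cL\text{ with }|R(a,y)|\le1 .
\end{equation}
Put $\cK_0(a)=T_a\mathcal Z$. Let $\cK_{k+1}(a)$ be the set of $\delta a$ such that, for every $y\in\mathcal Z$, some $\delta y\in\cK_k(y)$ makes $(\delta a,\delta y)$ tame. We call such a $\delta y$ a \emph{response} to $\delta a$.

Fix $k\ge1$ and a relatively compact semialgebraic coordinate chart $V\subset U$. Let $E_\Theta$ be the set of $x\in V$ such that, for some $a\in\mathcal Z$ over $x$, some coordinate vector at $x$ has no lift in $\cK_k(a)$.

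\begin{lemma}\label{lem:tame}
$E_\Theta$ is covered by $\Theta^CH^{n-1}$ balls of radius $H^{-1/2}$.
\end{lemma}
\begin{proof}
The conditions \eqref{eq:tame} are convex and define compact sets. Suppose that a vector has no lift in $\cK_k(a)$. By Helly's theorem, the conditions at boundedly many points $y$ are already incompatible. Apply Helly's theorem again to the tuple formed by $\delta a$ and these $\delta y$, and repeat. After $k$ steps we obtain a rooted tree of points of $\mathcal Z$, of bounded size. On this tree there is no family of tangent vectors which lifts the given vector at the root and is tame along every edge.

The set of such trees is semialgebraic in a bounded number of variables. By cylindrical decomposition \cite[Chapter~11]{BPR}, it has complexity at most $\Theta^C$. The same holds for its projection $E_\Theta$ and for suitable sections of its projections.

Let $\mathrm{pr}\colon\C^n\to\mathbb R^{2n-1}$ be an orthogonal projection. Choose such a section, assigning a tree to each point of $\mathrm{pr}(E_\Theta)$. For each edge and each $R\in\cL$ we get a function on $\mathrm{pr}(E_\Theta)$, which we set equal to $0$ unless $|R|\le1$. On each coordinate line, its real and imaginary parts have at most $\Theta^C$ intervals of monotonicity. So its partial derivatives have $L^1$ norm at most $\Theta^C$. Outside a set of measure $\Theta^C/H$, the section is therefore differentiable, and all these partial derivatives are at most $H/C'$, for any prescribed constant $C'$.

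At such a point the partial derivatives of the section are families of tangent vectors on the tree. Their images in $\C^n$ span a real hyperplane. Since $\mathrm{pr}$ is a contraction, every unit vector of this hyperplane is a real combination of them with coefficients at most $1$. Every vector of $\C^n$ is $v+\sqrt{-1}\,v'$, with $v,v'$ in the hyperplane and of no greater norm. As each $dR$ is complex linear, every unit vector has a tame lift to the tree if $C'$ is large. This contradicts the choice of the tree.

So every $\mathrm{pr}(E_\Theta)$ has measure at most $\Theta^C/H$. Let $V_i$ be the Vitushkin variations of $E_\Theta$, that is, the integrals of the number of components of its intersections with affine subspaces of codimension $i$. Then $V_{2n},V_{2n-1}\le\Theta^C/H$, and $V_i\le\Theta^C$ for all $i$. By \cite[Theorem~3.5]{YC}, $E_\Theta$ is covered by $C\sum_iV_i\varepsilon^{-i}$ balls of radius $\varepsilon$. Take $\varepsilon=H^{-1/2}$.
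\end{proof}

\subsection{Algebraic approximation of the leaves}
Fix a stratum and drop the index $i$. For $|y|\le e^L$, let $y(\nu)=\exp(\sum\nu_a\xi_a)\,y$ be the local leaf through $y$. It is defined for $|\nu|\le e^{-CL}$ and stays within distance $1$ of $y$. Put
\[
 d_w=g!\,L^{6g},\qquad d_u=L^5(d_w+1)^2,\qquad m_0=L^2d_u,\qquad m_1=L^6d_u .
\]
For each $l\le q$ there is a polynomial $P_l(a;u,w_l)$, of degree at most $d_u$ in $u$ and $d_w$ in $w_l$, such that
\begin{equation}\label{eq:siegel}
 (\xi^IP_l(a;\cdot))(a)=0\qquad(a\in Z,\ |I|<m_1).
\end{equation}
Indeed, there are more than $m_1^g$ unknown coefficients and at most $m_1^g$ equations. Cramer's rule gives a nonzero solution with coefficients in $\kk[Z]$ of degree at most $L^C$. For generic $a$, let $P_{l,a}$ be $P_l(a;\cdot)$ normalized so that its largest coefficient is $1$.

We call a quantity \emph{negligible} if it is at most $\exp(-L^{C_1})$. Here $C_1$ is a large constant, determined by the proofs of this section.

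\begin{lemma}\label{lem:leaf}
The list $\cL$ can be chosen so that the following holds. Let $a\in Z$ be generic and $|a|,|y|\le e^L/2$. Suppose that
\begin{equation}\label{eq:small}
 |\xi^IP_{l,a}(y)|\le\exp(-d_uL^4)\qquad(l\le q,\ |I|\le m_0).
\end{equation}
Then for each $\delta a$ there is a holomorphic map $\Phi$ from $\{|\nu|<e^{-2L^2}/2\}$ to $\C^q$ with the following property. If $y'\in Z$ is at negligible distance from $y(\nu)$ and $(\delta a,\delta y')$ is tame, then
\[
 |\vartheta(\delta y')-\Phi(\nu)|\le e^{-L^3}.
\]
\end{lemma}

\begin{proof}
Fix $l$ and put $\rho=e^{-L^2}$. Let $\widehat w(y,\nu)$ be the Taylor polynomial of order $m_0$ of $w_l(y(\nu))$. Define
\[
 Q_j(a,y,\nu)=(\partial_{w_l}^jP_{l,a})\bigl(u(y)+\nu,\ \widehat w(y,\nu)\bigr).
\]
For $|\nu|\le\rho$, Cauchy's estimates on the local leaf show that the Taylor remainders of order $m_0$ are at most $\exp(-0.9\,d_uL^4)$. With \eqref{eq:small}, this gives $|Q_0|\le\exp(-d_uL^4/2)$.

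Write $P_{l,a}=\sum_jc_j(u)w_l^j$. Consider the nonzero polynomials in $\nu$ among the $Q_j$ and the $c_j(u(y)+\nu)$. Their product has degree at most $L^C$. By Markov's inequality, it has no zero on a ball of radius $\rho L^{-C}$ around a point where its modulus is largest on $\{|\nu|\le\rho/2\}$. A polynomial of degree $m$ without zeros on a ball of radius $\rho'$ varies by a factor at most $2$ on the concentric ball of radius $\rho'/10m$.

So there is a point $\nu_0$, in a fixed grid of $L^C$ points, such that each of our polynomials is zero-free and varies by a factor at most $2$ on $\{|\nu-\nu_0|\le e^{-2L^2}\}$. A polynomial of degree $d_u$ that is zero-free on this ball grows by a factor at most $(1+e^{2L^2}|\nu-\nu_0|)^{d_u}$ away from its centre. Some $c_j$ has modulus at least $1$ somewhere on the unit polydisc. Hence $\max_j|c_j|\ge\exp(-3d_uL^2)$ at $\nu_0$, and so $\max_j|Q_j|\ge\exp(-4d_uL^2)$ there.

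Choose $j\le d_w$ maximizing $|Q_j|\exp(L^5(d_w+1-j)^2)$ at $\nu_0$. Then $|Q_j|\ge\exp(-5d_uL^2)$, so $j\ge1$. Maximality gives
\begin{equation}\label{eq:newton}
 |Q_{j-1}/Q_j|\le e^{-L^5},\qquad|Q_{j-1}Q_{j+1}/Q_j^2|\le e^{-L^5}.
\end{equation}
Put $R_l(a,y')=(Q_{j-1}/Q_j)(a,y',\nu_0)$. This is a rational function of $(a,y')$ of degree at most $L^C$.

For $y'=y(\nu)$ with $|\nu|\le e^{-2L^2}$, the values $Q_k(a,y',\nu_0)$ and $Q_k(a,y,\nu_0+\nu)$ differ by at most $\exp(-d_uL^4/2)$. So \eqref{eq:newton} persists on this piece of leaf, up to a constant factor. Cauchy's estimate gives $|R_l|,|\xi_aR_l|\le\eta/2$ on half of it, where $\eta=e^{-L^4}$. The second inequality in \eqref{eq:newton}, with Cauchy's estimate for $\widehat w$, gives
\[
 \partial_{w_k}R_l=\delta_{kl}+O(e^{-L}).
\]

Put in $\cL$ all the functions $R_l/\eta$, for all $l$, $j$ and grid points $\nu_0$. Put in also all ratios of two coefficients of $P_l(a;\cdot)$. If $\delta a$ belongs to a tame pair, the coefficients of $P_{l,a}$ have derivatives at most $H$ along $\delta a$. So $R_l$, its first derivatives in $y'$, and $\partial_aR_l(\delta a)$ are $\exp(L^C)$-Lipschitz in $y'$ near our piece of leaf. A negligible displacement of $y'$ therefore does not affect the estimates. Tameness gives
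\[
 \Bigl|\partial_aR_l(\delta a)+\sum_k\partial_{w_k}R_l\cdot\vartheta_k(\delta y')+\sum_b\xi_bR_l\cdot du_b(\delta y')\Bigr|\le H\eta,
 \qquad|\delta y'|\le CHe^L .
\]
So we may take $\Phi=-(\partial_wR)^{-1}\,\partial_aR(\delta a)$, evaluated at $y(\nu)$.
\end{proof}

Condition \eqref{eq:small} propagates along a disc, even if the disc solves the equations only near one point. For a disc $f$, write $\mathbf y(z)$ for the vector of its jet coordinates and $1/\sigma[f]$.

\begin{lemma}\label{lem:prop}
Let $\Omega\subset\D$ be a simply connected domain with Green function $g_\Omega$, on which the jet coordinates of $f$ are at most $e^L$. Let $z_0,z\in\Omega$ satisfy $g_\Omega(z,z_0)\ge1/L$. Let $a,y\in Z$ have norm at most $e^L/2$, with $a$ generic. Suppose that $y$ is at negligible distance from $\mathbf y(z)$. Suppose also that the disc $\Delta=\{|\zeta-z_0|\le e^{-L^2}\}$ lies in $\Omega$, and that each point of $\mathbf y(\Delta)$ is at negligible distance from some $a(\nu)$ with $|\nu|\le e^{-L^2/2}$. Then \eqref{eq:small} holds.
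\end{lemma}
\begin{proof}
For $|I|\le m_0$, the function $\xi^IP_{l,a}$ is a polynomial of degree at most $Cm_0$ in the coordinates of $Z$. Its coefficients are at most $\exp(Cm_0\log L)$. Multiplying by $\sigma^{Cm_0}$ turns it into a polynomial $G$ in the jet coordinates, and $|G[f]|\le e^{Cm_0L}$ on $\Omega$.

By \eqref{eq:siegel} and the Schwarz lemma on the local leaf, $|G[f]|\le\exp(-m_1L^2/4)$ on $\Delta$. The harmonic measure of $\Delta$ at $z$ is at least $\min\{1,g_\Omega(z,z_0)/(L^2+1)\}\ge1/2L^3$. The two-constants theorem gives
\[
 \log|G[f](z)|\le Cm_0L-m_1/8L=Cd_uL^3-d_uL^5/8 .
\]
Dividing by $\sigma^{Cm_0}$ and moving from $\mathbf y(z)$ to $y$ proves \eqref{eq:small}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

\subsection{The exceptional set}
Put $C_*=10C_1+20$ and define
\[
 \Lambda_d=\Theta^c,\qquad\theta_i=\Lambda_{i+1}^{C_*},\qquad\Lambda_i=\theta_i^4,\qquad L_i=\lceil\Lambda_i^5\rceil\qquad(0\le i<d),
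\]
where $c>0$ is chosen so that $\Lambda_0=\Theta^{1/2}$. Besides the functions already listed, we put in $\cL$:
\begin{itemize}
\item the functions $e^tg(\pi y)$, for integers $|t|\le\Theta$, where $g$ is one of the generators or boundary equations of our charts of $X$;
\item the coordinates of $F(\pi a)-F(\pi y)$, multiplied by $\exp(\min(L_i,L_{i'})^{C_1})$;
\item for $i=i'$, the coordinates of $a-y$, multiplied by $\exp(L_i^{C_1})$.
\end{itemize}
The first item ensures that $d\pi(\delta y)$ has norm at most $CH$ in $T_X(-\log B)$ for every response $\delta y$ at a point with $\|F\|\le2e^{\Lambda_0}$. The other two say that a response at a nearby point is close to the original vector.

The number $k$ of moves in Lemma~\ref{lem:tame} is a constant fixed in \S\ref{sec:walk}. Cover $U$ by countably many charts $V$. Let $E$ consist of the non-generic points of $U$, together with the points of each $V$ that lie within $H^{-1/2}$ of $E_\Theta$ for infinitely many $\Theta$. For $s>2n-2$ we have $\sum_\Theta\Theta^CH^{n-1-s/2}<\infty$. By Lemma~\ref{lem:tame}, $E$ has Hausdorff dimension at most $2n-2$.

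Fix $x\notin E$, and suppose that the conclusion of Theorem~\ref{thm:A} fails at $x$. For a disc $f$ put $Y=\log\|F\circ f\|$, a nonnegative subharmonic function. Let $T(t)$ be its mean on $\{|z|=e^t\}$. For some $t_0<0$, the numbers $T(t_0)$ are unbounded over the discs centred at $x$.

If $T(t_0)$ is large, Borel's lemma gives $t\in[t_0,t_0/2]$ with $T(t+\delta)\le2T(t)$, where $\delta=(\log T(t))^{-2}$. Put $\Theta=\lfloor T(t)\rfloor$ and replace $f(z)$ by $f(e^{t+\delta/2}z^{\Theta^2})$. By the Poisson formula and the Schwarz lemma, we obtain for arbitrarily large $\Theta$ a disc $f$ centred at $x$ such that:
\begin{enumerate}
\item[(N1)] $Y\le\Theta(\log\Theta)^3$ on $\D$;
\item[(N2)] the mean of $Y$ on $\{|z|=1-\Theta^{-3}\}$ is at least $\Theta$;
\item[(N3)] $|F\circ f-F(x)|\le e^{-\Theta^2/2}$ on $\{|z|\le1/2\}$.
\end{enumerate}
We show that this is impossible for large $\Theta$. From now on, constants may depend on $x$.

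\subsection{A random walk}\label{sec:walk}
Put $\varrho=\Theta^{-100}$. Let $z_0=0$, and let $z_{m+1}$ be uniformly distributed in $B(z_m,\varrho/10)$. We realize this walk by stopping a Brownian motion on circles of random radius. By (N1), (N2) and subharmonicity,
\begin{equation}\label{eq:big}
 \mathbf P\bigl(Y\ge\Theta/2\text{ at the first }z_m\text{ with }|z_m|\ge1-\Theta^{-3}\bigr)\ge\tfrac12(\log\Theta)^{-3}.
\end{equation}

Let $Y^*(z)$ be the supremum of $Y$ on $B(z,3\varrho)$. The \emph{index} of $z$ is the least $i<d$ with
\[
 \sup_{B(z,\varrho)}|\sigma_i[f]|>e^{-\theta_i},
\]
and it is $d$ if there is none. The \emph{phase} at time $m$ is the least index among $z_0,\dots,z_m$. The constant jet at the generic point $x$ is not a zero of $\fa_d$. By (N3), the initial phase is the first $i<d$ such that $\sigma_i$ does not vanish on this jet.

The walk ends with an \emph{escape} from phase $i$ if, at a step taken in phase $i$, it reaches a point with $Y^*\ge\Lambda_i$. It also ends when $|z_m|\ge1-\Theta^{-3}$, or with one of the \emph{failures} listed below. These tests are made before the phase is updated. We will show that escapes and failures have total probability $O(\Lambda_d^{-1/2})$. Every other walk ends with $Y<\Lambda_0$, so this contradicts \eqref{eq:big}.

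\emph{Regular points.} Fix $h\in\cR$. For large $\Theta$ we have $|h[f]|\le e^{\Theta^2}$ on $\{|z|\le1-\Theta^{-3}/10\}$. Apply the Poisson--Jensen formula on discs of radius comparable to $\Theta^{-3}$, or Cauchy's estimate where $|h[f]|\le e^{-\Theta^2}$ on such a disc. We obtain
\begin{equation}\label{eq:reg}
 |h[f]'|\le\Theta^{1000}\max\bigl(|h[f]|,e^{-\Theta^2}\bigr)
\end{equation}
on $\{|z|\le1-\Theta^{-3}/2\}$, outside a set of area at most $\Theta^{-600}$. Enumerate $\cR$. Call $z$ \emph{regular} if \eqref{eq:reg} holds for an initial segment of this enumeration, whose length tends to infinity sufficiently slowly with $\Theta$. At a regular point with $Y\le\Lambda_0$, the jet of $f$ has $|\cdot|_{\log}\le\Theta^C$.

\emph{Blocks.} Consider phase $i$, and write $\Lambda=\Lambda_i$, $L=L_i$ and $\sigma=\sigma_i$. Let $\Omega$ be the component, containing the first point of the phase, of the set where the jet coordinates of $Z_i$ are less than $e^{2\Lambda}$ along $f$. By the maximum principle $\Omega$ is simply connected. It contains $B(z_m,2\varrho)$ for each $z_m$ from which a step is taken in this phase.

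We divide the phase into \emph{blocks}. A block with initial point $z_*$ lasts until $g_\Omega(z_m,z_*)<4/L$, and then $z_m$ starts a new block. By Harnack's inequality, $g_\Omega(\cdot,z_*)\ge1/L$ on $B(z_m,\varrho/2)$ whenever a step is taken from $z_m$ in this block.

\emph{Failures.} At a step taken in phase $i$, the walk fails at $z_m$ in each of the following cases.
\begin{enumerate}
\item[(F1)] $z_m$ is not regular, or $m>\varrho^{-3}$.
\item[(F2)] $Y^*(z_m)\ge\Lambda$ but $Y(z_m)<\Lambda-1$.
\item[(F3)] The phase has completed $k_0$ blocks, where $k_0$ is a constant chosen below.
\item[(F4)] The index drops to some $i'<i$, but $|\sigma_{i'}[f](z_m)|<\exp(-\theta_{i'}(\log\Theta)^2)$.
\item[(F5)] $|\sigma[f](z_m)|$ or $|b(z_m)|$ is less than $\exp(-\Lambda^{3/2})$, where $b$ is defined in \S\ref{sec:fields}.
\end{enumerate}

\begin{lemma}\label{lem:fail}
For a suitable $k_0$, the failures \textup{(F1)--(F4)} have probability $O(\Theta^{-1})$.
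\end{lemma}
\begin{proof}
The expected number of steps is $O(\varrho^{-2})$, and each step has density $O(\varrho^{-2})$. This deals with (F1).

For (F4), condition on $z_{m-1}$. We have $|\sigma_{i'}[f]|\le e^{C\Lambda}$ on $B(z_{m-1},2\varrho)$, and $\Lambda\le\theta_{i'}$. If the index can drop to $i'$, then $|\sigma_{i'}[f]|>e^{-\theta_{i'}}$ somewhere on $B(z_{m-1},1.1\varrho)$. Cartan's minimum modulus theorem bounds the probability of (F4) at this step by $\exp(-(\log\Theta)^2/C)$.

For (F2), note that the nonzero coordinates of $F$ do not vanish at $x$. By (N1) and Jensen's formula, along $f$ they have $O(\Theta^5)$ zeros in $\{|z|\le1-\Theta^{-3}/4\}$. The Poisson--Jensen formula gives $Y^*\le Y+1$ at distance at least $\sqrt\varrho$ from these zeros. So in case (F2), for one such zero $\zeta$, the ball $B(\zeta,2\sqrt\varrho)$ contains $z_m$ and meets $\{Y\ge\Lambda\}$. By the maximum principle, a connected subset of $\{Y\ge\Lambda\}$ joins this ball to $\partial\D$. The Brownian motion has reached the ball without meeting that set. By Beurling's projection theorem, this has probability $O((\Theta^3\sqrt\varrho)^{1/2})$. Now sum over $\zeta$ and $i$.

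For (F3), identify $\Omega$ with the unit disc so that the phase starts at $0$. Let $\psi$ be the square root of a Poisson kernel. It is superharmonic and $\psi(0)=1$. Its mean on the circle $\{g_\Omega(\cdot,z_*)=4/L\}$ is $O(L^{-1/2}\log L)\,\psi(z_*)$. So the expectation of $\psi$ at the end of block $k_0$, on the event that this block is completed, is at most $L^{-k_0/3}$.

The end point lies in one of $O(\varrho^{-2})$ balls of radius $\varrho/10$, each at distance at least $\varrho$ from $\partial\Omega$. For each ball, a suitable choice of the pole gives $\psi\ge1/C$ on it. So (F3) has probability $O(\varrho^{-2}L^{-k_0/3})$. Since $L\ge\Theta^c$, a constant $k_0$ suffices.
\end{proof}

We fix the number of moves to be $k=d(k_0+3)$.

\subsection{Variation fields along the walk}\label{sec:fields}
Suppose that a step is taken from $z_m$ in phase $i$. Then $|\sigma_l[f]|\le e^{-\theta_{i-1}}$ on $B(z_m,\varrho)$ for all $l<i$. Call a point of $B(z_m,\varrho/2)$ \emph{good} if $|\sigma[f]|\ge e^{-\Lambda^4}$ there.

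By (Z1) and Cauchy's estimates, each fixed $h\in\fp_i$ satisfies $|h[f]|\le e^{-\theta_{i-1}/C}$ at good points. For $i=0$ it vanishes identically. Recall that $\theta_{i-1}=\Lambda^{C_*}$. By the \L ojasiewicz inequality, $\mathbf y(z)$ is then within $\exp(-L^{C_1+2})$ of $Z_i$. We choose a generic point $y(z)\in Z_i$ within $\exp(-L^{C_1+1})$ of it, from a fixed countable dense set. It satisfies $|y(z)|\le e^L/2$.

The relations $\vartheta_l(D)=0$ hold modulo $\fp_i$. So Gronwall's lemma gives the following fact.
\begin{enumerate}
\item[$(*)$] If $\zeta$ is good and $|z-\zeta|\le e^{-L^2}$, then $\mathbf y(z)$ and $y(z)$ are at negligible distance from $y(\zeta)(\nu)$, where $\nu=u[f](z)-u[f](\zeta)$.
\end{enumerate}

Each block has a base point $a=y(z_*)$ and $n$ tangent vectors $\delta a^1,\dots,\delta a^n$ there. They are chosen as follows.
\begin{itemize}
\item In the first block, $\pi a$ is within $H^{-1/2}$ of $x$, so $\pi a\notin E_\Theta$. We take lifts in $\cK_k(a)$ of the coordinate vectors.
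\item Within a block we choose, for each good $z$, responses $\delta y^1(z),\dots,\delta y^n(z)$ at $y(z)$.
\item When a new block starts in the same phase, these responses are its base vectors.
\item When the phase drops to $i'$ at $z_m$, we respond once more, from $y(z_m)\in Z_i$ to the corresponding point of $Z_{i'}$.
\end{itemize}
By (F3), fewer than $k$ moves are needed.

For a subset $I\subset\{1,\dots,n\}$ with $\rk S_i$ elements, let $v_I(z)$ be the exterior product of the $d\pi(\delta y^l(z))$, $l\in I$. We view it as a linear form on $\det S_i$. Let $\mathsf v(z)$ be the largest of the norms of these forms. Choose a frame $\beta$ of $\det S_i$ whose coefficients are polynomials in the jets, and put
\[
 b(z)=\bigl(v_I(\beta)\bigr)_I,\qquad s(z)=\bigl(v_I^{\otimes e}(\Psi_i)\bigr)_I .
\]
Tameness and \eqref{eq:cert} give, at all good points,
\begin{equation}\label{eq:bounds}
 |b|\le e^{C\Lambda}\,\mathsf v,\qquad\mathsf v\le H^C,\qquad|s|\le H^C\,|y(z)|_{\log}^C\,e^{-Y}.
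\end{equation}
In particular $|b|,|s|\le e^{C\Lambda}$. Since $\beta$ and $\Psi_i$ have no zeros on $Z_i$, we also have
\begin{equation}\label{eq:lower}
 |b|,|s|\ge\min(1,\mathsf v)^C\,(2+|y(z)|)^{-C}.
\end{equation}

\begin{lemma}\label{lem:holo}
Suppose that a step is taken from $z_m$. Then there are holomorphic maps $b^*,s^*$ on $B(z_m,\varrho/4)$, bounded by $e^{C\Lambda}$, which differ from $b,s$ by at most $e^{-\Lambda^2}$ wherever $|\sigma[f]|\ge\exp(-\Lambda^{3/2})$.
\end{lemma}
\begin{proof}
Let $\zeta$ be good. By $(*)$ at $z_*$ and Lemma~\ref{lem:prop}, the pair $(a,y(\zeta))$ satisfies \eqref{eq:small}. Since $S_i$ annihilates $\cG_i$, the maps $b$ and $s$ are polynomials in the $\vartheta(\delta y^l)$, with coefficients regular on $Z_i$. By Lemma~\ref{lem:leaf} and $(*)$ at $\zeta$, they are within $e^{-L^3/2}$ of holomorphic maps on $B(\zeta,e^{-3L^2})$. Mollify at this scale. We obtain smooth maps within $e^{-L^3/3}$ of $b$ and $s$, whose $\bar\partial$-derivatives are at most $e^{-L^3/3}$.

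We have $|\sigma[f](z_m)|\ge\exp(-\Lambda^{3/2})$, and $|\sigma[f]|\le e^{C\Lambda}$ on $B(z_m,2\varrho)$. By Cartan's theorem, the points of $B(z_m,\varrho/2)$ with $|\sigma[f]|<2e^{-\Lambda^4}$ are covered by discs with sum of radii at most $\exp(-\Lambda^{5/2}/C)$. We may assume that each disc contains such a point. Then every point with $|\sigma[f]|\ge\exp(-\Lambda^{3/2})$ is at distance at least $\exp(-2\Lambda^{3/2})$ from the discs.

Choose a circle about $z_m$, of radius between $\varrho/3$ and $0.4\varrho$, which misses the discs. Apply the Cauchy--Pompeiu formula inside this circle and outside the discs. The integrals over the circle define $b^*$ and $s^*$. The remaining terms are at most $\exp(C\Lambda^{3/2}-\Lambda^{5/2}/C)$.
\end{proof}

\begin{lemma}\label{lem:entry}
At the first point of phase $i$, we have $|\sigma[f]|,|b|,|s|\ge\exp(-\Lambda_i^{1/2})$.
\end{lemma}
\begin{proof}
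In the initial phase $|y|\le C$ and $\mathsf v\ge1/C$, so \eqref{eq:lower} applies. Suppose now that phase $i$ is entered at $z$ from phase $l>i$. Let $y_i\in Z_i$ and $y_l\in Z_l$ be the two points attached to $z$. There was no escape and no failure (F4). Hence
\[
 \log|y_i|\le C\Lambda_l+\theta_i(\log\Theta)^2\le\Lambda_i^{1/3}.
\]
By \eqref{eq:lower}, it suffices to show that $\mathsf v\ge e^{-\theta_i}$ in the new phase.

We claim that, for large $\Theta$, every unit vector of $S_i(y_i)$ is within $\exp(-\Lambda_l^2)$ of $S_l(y_l)$. Here covectors at the nearby points $\pi y_i$ and $\pi y_l$ are compared in the ambient space $\C^N$. Suppose not. Take a sequence of counterexamples with $\Theta\to\infty$ and fixed $i,l$, and read all estimates along an ultrafilter.

Let $\mathfrak q$ be the set of $h\in\cR$ with $|h[f](z)|\le\exp(-C\Lambda_i^{1/2})$ for every $C$. It is a prime ideal which contains $\fp_i$ but not $\sigma_i$. It is a differential ideal by \eqref{eq:reg}, because $z$ is regular. In the fraction field of $\cR/\mathfrak q$, let $\cO$ be the valuation ring of elements whose values at $z$ are at most $\exp(C\Lambda_l^2)$ for some $C$. It contains $\cR/\mathfrak q$. By \eqref{eq:reg}, $D$ preserves $\cO$ and its maximal ideal.

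The elements of $\fp_l$ lie in the maximal ideal, because $\theta_{l-1}=\Lambda_l^{C_*}$. The element $\sigma_l$ is a unit, because (F5) did not occur. By (Z2), the reduction of $S_i$ is contained in that of $S_l$. This contradicts the choice of the sequence, and proves the claim.

Since (F5) did not occur, \eqref{eq:bounds} gives $\mathsf v\ge\exp(-C\Lambda_l^{3/2})$ in the old phase. So the map $S_l(y_l)\to\C^n$ given by evaluation on the $n$ vectors $d\pi(\delta y^1),\dots,d\pi(\delta y^n)$ has all its singular values at least $\exp(-C\Lambda_l^{3/2})$. The extra move changes these vectors by at most $H\exp(-L_l^{C_1})$. By the claim, the same lower bound holds on $S_i(y_i)$. Finally $C\Lambda_l^{3/2}\le\theta_i$.
\end{proof}

\subsection{Conclusion}
Fix a phase $i$, and put
\[
 \lambda(t)=\log\max\bigl(|t|,\exp(-\Lambda^{3/2})\bigr).
\]
If the phase ends at a point with $|\sigma[f]|<\exp(-\Lambda^{3/2})$, we assign to $b$ and $s$ there the values of $b^*$ and $s^*$ from the previous step.

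The function $\lambda$ of a holomorphic map is subharmonic. By Lemma~\ref{lem:holo}, the processes $\lambda(\sigma[f])$, $\lambda(b)$ and $\lambda(s)$ are therefore submartingales during the phase, up to an error $e^{-\Lambda^2/2}$ per step. This remains true at a change of block, because a response at the base point differs from the base vector by at most $H\exp(-L^{C_1})$. By (F1), the total error is less than $1$.

All three processes are at most $C\Lambda$. By Lemma~\ref{lem:entry} they start above $-\Lambda^{1/2}$. Optional stopping for the first two shows that (F5) occurs in this phase with probability $O(\Lambda^{-1/2})$. With Lemma~\ref{lem:fail}, this bound holds for all failures in the phase.

If the phase ends without failure, its last point is regular. There \eqref{eq:bounds} gives
\[
 \lambda(s)\le C(\log\Theta)^2-Y .
\]
At an escape we have moreover $Y\ge\Lambda-1$, by (F2). Let $p_i$ be the probability of an escape from phase $i$ without failure. Optional stopping for $\lambda(s)$, on the event that the phase is entered, gives
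\[
 -\Lambda^{1/2}-1\le C(\log\Theta)^2-(\Lambda-1)\,p_i+C\Lambda\cdot\Lambda^{-1/2}.
\]
Hence $p_i=O(\Lambda_i^{-1/2})$.

Summing over the phases, escapes and failures have total probability $O(\Theta^{-c/2})$. For large $\Theta$ this contradicts \eqref{eq:big}, and Theorem~\ref{thm:A} is proved. \qed

\begin{proof}[Proof of Corollary~\ref{cor:B}]
The variety $\PP^n\setminus B$ is affine, and $K_{\PP^n}+B$ is ample. Apply Theorem~\ref{thm:A}.
\end{proof}

\begin{thebibliography}{AMP95}\small
\bibitem[AK00]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. \textbf{139} (2000), 241--273.
\bibitem[AMP95]{AMP} E.~Aranda-Bricaire, C.~H.~Moog and J.-B.~Pomet, \emph{A linear algebraic framework for dynamic feedback linearization}, IEEE Trans. Automat. Control \textbf{40} (1995), 127--132.
\bibitem[BPR06]{BPR} S.~Basu, R.~Pollack and M.-F.~Roy, \emph{Algorithms in Real Algebraic Geometry}, 2nd ed., Springer, 2006.
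\bibitem[BM16]{BM} F.~Bogomolov and M.~McQuillan, \emph{Rational curves on foliated varieties}, in: Foliation Theory in Algebraic Geometry, Springer, 2016, 21--51.
\bibitem[Bos01]{Bos} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.
\bibitem[Cad26]{Cad} B.~Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.
\bibitem[CP19]{CP} F.~Campana and M.~P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES \textbf{129} (2019), 1--49.
\bibitem[Dem11]{Dem11} J.-P.~Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011), 1165--1207.
\bibitem[Dem21]{Dem21} J.-P.~Demailly, \emph{On the locus of higher order jets of entire curves in complex projective varieties}, arXiv:2106.06388.
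\bibitem[DR15]{DR} S.~Diverio and E.~Rousseau, \emph{The exceptional set and the Green--Griffiths locus do not always coincide}, Enseign. Math. \textbf{61} (2015), 417--452.
\bibitem[GKP16]{GKP} D.~Greb, S.~Kebekus and T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), 536--570.
\bibitem[GG80]{GG} M.~Green and P.~Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, in: The Chern Symposium 1979, Springer, 1980, 41--74.
\bibitem[GHX26]{GHX} B.~Guo, L.~Hou and S.-Y.~Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.
\bibitem[KK73]{KK} P.~Kiernan and S.~Kobayashi, \emph{Holomorphic mappings into projective space with lacunary hyperplanes}, Nagoya Math. J. \textbf{50} (1973), 199--216.
\bibitem[KO75]{KO} S.~Kobayashi and T.~Ochiai, \emph{Meromorphic mappings onto compact complex spaces of general type}, Invent. Math. \textbf{31} (1975), 7--16.
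\bibitem[Kol73]{Kol} E.~R.~Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, 1973.
\bibitem[Lan86]{Lan} S.~Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. \textbf{14} (1986), 159--205.
\bibitem[OAI26]{OAI} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, 23 September 2026, \url{https://github.com/openai/math}.
\bibitem[QT26]{QT} X.~Qin and Y.~Tian, \emph{Brody hyperbolicity, canonical ampleness, and subvarieties of general type}, arXiv:2611.41453.
\bibitem[Sei66]{Sei} A.~Seidenberg, \emph{Derivations and integral closure}, Pacific J. Math. \textbf{16} (1966), 167--173.
\bibitem[YC04]{YC} Y.~Yomdin and G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. \textbf{1834}, Springer, 2004.
\bibitem[Zha26]{Zha} S.~Zhang, \emph{Remark on Kobayashi's conjecture: a volume Schwarz lemma}, arXiv:2611.26524.
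\end{thebibliography}
\end{document}
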